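\documentclass{amsart}
\usepackage{amsmath,amssymb,slashed,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title[$L^2$ Harmonic Forms on Parabolic Higgs Moduli Spaces]{Hidden $\Sp(1)$-symmetry and $L^2$ Harmonic Forms on Moduli Spaces of Parabolic Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

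\begin{abstract}
We show that the $L^2$ harmonic forms on every moduli space of parabolic Higgs bundles with generic weights are given by the image of compactly supported cohomology in ordinary cohomology. For indivisible parabolic type we obtain the dimensions conjectured by Hausel; over $\PP^1$ they are root multiplicities of Kac--Moody algebras. The proof uses the hidden $\Sp(1)$-symmetry of the Laplacian to obtain a uniform spectral gap, and needs no asymptotic model of the metric.
\end{abstract}

\maketitle

\section{Introduction}
The Lefschetz operators of a K\"ahler manifold generate an $\Sp(1)$-action on differential forms. This symmetry is hidden: it does not commute with $d+d^*$, but it commutes with its square. On a hyperK\"ahler manifold it lies in Verbitsky's $\Sp(4,\C)$ \cite{Ver}, and Leung--Yau \cite{LY} used a second copy of $\Sp(1)$, generated by the anti-holomorphic symplectic form, to compare a twistor family of Dirac Laplacians. Their method is to express the term by which two Laplacians differ through Lefschetz operators, and then to apply the symmetry to this term alone.

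In this paper we apply the classical Lefschetz symmetry to a family of K\"ahler metrics, in order to find the $L^2$ harmonic forms on certain non-compact moduli spaces. For a complete manifold $M$, let $\cH^j(M)$ be the space of closed and coclosed $L^2$ forms of degree $j$, and put
\[
H^j_!(M)=\operatorname{Im}\bigl(H^j_c(M,\C)\to H^j(M,\C)\bigr).
\]

Fix a compact Riemann surface of genus $g$ with $k\geq1$ marked points, a rank $n\geq2$, and at the $i$-th point distinct weights $a^i_j\in[0,1)$ with multiplicities $\mu^i_j$ adding up to $n$. Assume that the numbers $e^{2\pi\sqrt{-1}a^i_j}$ are generic in the sense of Appendix \ref{app}. Let $\cM$ be the moduli space of stable parabolic Higgs bundles of parabolic degree zero and fixed determinant, whose Higgs field is trace-free with residues strictly triangular for the flags. It carries a complete hyperK\"ahler $L^2$ metric \cite{Kon,BB}, on which the group $\Gamma$ of $n$-torsion line bundles acts by isometries.

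The type $\mu=(\mu^i_j)$ is \emph{indivisible} if the $\mu^i_j$ have no common factor, as happens when one of the flags is complete. It defines a star-shaped quiver with dimension vector $v$, equal to $n$ at the centre and to $n-\mu^i_1,\ n-\mu^i_1-\mu^i_2,\dots$ along the $i$-th leg. Let $m_v$ be the multiplicity of $v$ as a root of the Kac--Moody algebra of this quiver. Our main result is the following.

\begin{theorem}\label{main}
Let $d=\dim_\C\cM$. Then $\cH^j(\cM)=0$ for $j\neq d$, and taking de Rham classes gives an isomorphism $\cH^d(\cM)\cong H^d_!(\cM)$. If $\mu$ is indivisible, then
\[
\dim\cH^d(\cM)^\Gamma=
\begin{cases}
m_v&\text{if }g=0,\\
1&\text{if }g=1,\\
0&\text{if }g\geq2.
\end{cases}
\]
\end{theorem}

The $\Gamma$-invariant forms are the harmonic forms on the $\PGL_n$ moduli space $\cM/\Gamma$, and $\Gamma$ is trivial for $g=0$. For divisible $\mu$, and for the non-trivial characters of $\Gamma$, the theorem reduces the question to topology, but we do not compute the dimension.

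The analytic part of Theorem \ref{main} holds in much greater generality.

\begin{definition}\label{adm}
A K\"ahler form $\omega$ on a smooth quasi-projective variety $M$ is \emph{admissible} if there is an algebraic $\C^*$-action, with $S^1$ preserving $\omega$, such that:
\begin{enumerate}
\item the action $\varphi_t$ of $e^t$ is the gradient flow of a function $f\geq0$ with $|df|^2\leq2f$;
\item there is a proper morphism $h=(h_1,\dots,h_m):M\to\C^m$ with $h_j\circ\varphi_t=e^{w_jt}h_j$ and $|h_j|\leq C(1+f)^{w_j/2}$, for some $w_j>0$.
\end{enumerate}
\end{definition}

These conditions imply that $f$ is proper and that the metric is complete.

\begin{theorem}\label{general}
If $(M,\omega)$ is admissible of complex dimension $d$, then taking de Rham classes gives an isomorphism $\cH^d(M)\cong H^d_!(M)$.
\end{theorem}

Some growth condition is needed: the Taub--NUT metric on $\C^2$ carries a non-zero exact $L^2$ harmonic form. Besides $\cM$, the theorem applies to linear quotients.

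\begin{corollary}\label{quot}
Let $M$ be the hyperK\"ahler quotient of a quaternionic representation of a compact Lie group, at a central level with zero complex part on which the group acts freely. Then $\cH^j(M)\cong H^j_!(M)$ in the middle degree, and $\cH^j(M)=0$ otherwise.
\end{corollary}

\subsection{Harmonic forms predicted by S-duality}
The expectation that $\cH^*=H^*_!$ on gauge-theoretic moduli spaces goes back to Vafa--Witten \cite{VW} and Segal--Selby \cite{SS}. Hausel \cite[Problem 1.1]{Hau2} asked for the $L^2$ harmonic forms on moduli spaces of Higgs bundles, and in \cite[Section 4]{Hau2} he conjectured the values $m_v,1,0$ for $\dim H^d_!(\cM/\Gamma)$. Without marked points, the group $H^d_!$ had been shown to vanish by Hausel \cite{Hau1} in rank two and by Heinloth \cite{Hei} for $\PGL_n$.

On the analytic side, Hitchin \cite{Hit} proved the vanishing outside the middle degree. The results we know in the middle degree rest on a description of the metric at infinity. They cover gravitational instantons \cite{HHM}, hence $\cM$ in rank two over the four-punctured sphere \cite{FMSW}, as well as Hilbert schemes of points in $\C^2$ \cite{KR} and quiver varieties with suitably generic parameters \cite{DR}. We know of no such description for $\cM$ in general near the singular Hitchin fibres, and to our knowledge the middle degree was open for parabolic moduli spaces with $d>2$.

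\subsection{The role of the hidden symmetry}
When a K\"ahler form moves in the direction $\theta$, the inner product on forms changes by $[L_\theta,\Lambda]$. Since $\Lambda$ preserves each eigenspace of the Laplacian, an eigenvalue feels only the compression of $L_\theta$ to its own eigenspace. It follows that the reciprocal of the first positive eigenvalue, on forms of all degrees, is a Lipschitz function of the K\"ahler potential in the uniform norm. This lets us place large regions of $M$ inside a fixed projective manifold with a controlled spectral gap. The remaining steps are topological.

For functions, the variation formula is due to Apostolov--Jakobson--Kokarev \cite{AJK}. It is also related to the independence of D-terms in the work of Cecotti--Vafa \cite{CV}. Our use of a moving branched cover is borrowed from the theory of middle convolution \cite{Katz}.

The dimension count uses a second Lefschetz symmetry. As in \cite{LY}, the Weyl element attached to a holomorphic symplectic form carries information from one edge of a diamond to another. The symmetry needed here is Mellit's curious hard Lefschetz theorem \cite{Mel3}. The relation it gives between pure cohomology and the middle Betti number was anticipated by Hausel--Rodriguez-Villegas \cite{HV}.

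The paper is organized as follows. Section \ref{sec2} derives the estimates that come from the hidden symmetry. Section \ref{sec3} proves Theorem \ref{general}. Section \ref{sec4} proves Theorem \ref{main} and Corollary \ref{quot}. Appendix \ref{app} states the results on character varieties that we quote.

\section{$\Sp(1)$-Symmetry and the Spectrum of the Laplacian}\label{sec2}
We write $L_\theta$ for wedge product with $\theta$, and $\Lambda$ for the adjoint of $L_\omega$. We normalize $d^c$ so that $\mathcal{L}_{\nabla f}\omega=dd^cf$ in Definition \ref{adm}.

\subsection{The $\Sp(1)$-action generated by the K\"ahler form}
Let $Y$ be a compact complex manifold of dimension $d$, let $G$ be a finite group acting holomorphically on it, and fix a character of $G$. In this subsection, Laplacians act on the forms of all degrees that transform by this character. For a $G$-invariant K\"ahler form $\omega$, let $\lambda(\omega)$ be the smallest positive eigenvalue of the Hodge Laplacian $\Delta$, let $P$ be the projection onto its eigenspace, and put $\nu=1/\lambda$.

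\begin{lemma}\label{var}
Along a segment $\omega_t=\omega+t\theta$ of invariant K\"ahler forms, $\nu$ is Lipschitz, and for almost all $t$,
\[
|\dot\nu|\leq C_d\,\nu\,\|PL_\theta P\|.
\]
The constant depends only on $d$.
\end{lemma}
\begin{proof}
Diagonalize $\theta$ at a point, with eigenvalues $\theta_j$ relative to $\omega_t$. The operator $S=[L_\theta,\Lambda]$ multiplies $dz^I\wedge d\bar z^J$ by $\sum_{j\in I}\theta_j+\sum_{j\in J}\theta_j-\sum_j\theta_j$. Therefore the derivative of the $L^2$ inner product is $-\langle S\,\cdot,\cdot\rangle$. The derivative of $d^*$ is then $[S,d^*]$, and
\[
\dot\Delta=d[S,d^*]+[S,d^*]d.
\]
The kernel of $\Delta$ has constant dimension. By analytic perturbation theory, $\lambda$ is Lipschitz and its one-sided derivatives are eigenvalues of $P\dot\Delta P$. Now $P$ commutes with $d$ and $d^*$, which have norm at most $\sqrt\lambda$ on its range. Hence $|\dot\lambda|\leq4\lambda\|PSP\|$.

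The hidden symmetry says that $P$ also commutes with $\Lambda$. Thus $PSP=[PL_\theta P,\Lambda]$, and $\|\Lambda\|$ depends only on $d$.
\end{proof}

\begin{proposition}\label{pot}
If $\omega$ and $\omega+dd^c\psi$ are invariant K\"ahler forms, then
\[
|\nu(\omega+dd^c\psi)-\nu(\omega)|\leq C_d\sup|\psi|.
\]
\end{proposition}
\begin{proof}
By averaging we may take $\psi$ invariant. For $\theta=dd^c\psi$ we have
\[
L_\theta=d\,[d^c,\psi]+[d^c,\psi]\,d.
\]
Both $d$ and $d^c$ commute with $P$ and have norm $O(\sqrt\lambda)$ on its range. So $\|PL_\theta P\|\leq C\lambda\sup|\psi|$, and Lemma \ref{var} gives $|\dot\nu|\leq C_d\sup|\psi|$.
\end{proof}

\subsection{The $\Sp(1)$-action generated by the anti-holomorphic symplectic form}
The next statement is due to Hitchin \cite{Hit}. We include a proof because it follows at once from the argument of \cite{LY}.

\begin{proposition}\label{van}
Let $(M,\omega_I)$ be admissible and hyperK\"ahler, of complex dimension $d$. Suppose that $S^1$ acts on $\omega_J+\sqrt{-1}\omega_K$ with non-zero weight. Then $\cH^j(M)=0$ for $j\neq d$.
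\end{proposition}
\begin{proof}
By Cartan's formula, $\omega_J=d\vartheta$ with $|\vartheta|\leq C\sqrt f$. Twist by the connection $d-\sqrt{-1}t\vartheta$, where $t\in\mathbb R$, and put
\[
\Box_t=\nabla_t^*\nabla_t+(\Delta-\nabla^*\nabla).
\]
This operator commutes with $\Sp(4,\C)$, by \cite[Lemma 3.6]{LY} and \cite{Ver}. The Lichnerowicz formula reads $\slashed D_J^2=\Box_t+2tH_{\overline\Omega}$, where $H_{\overline\Omega}=q-d/2$ on forms of $J$-type $(p,q)$.

The Weyl element of the $\Sp(1)$ in \cite[Proposition 2.5]{LY} is unitary and reverses the sign of $H_{\overline\Omega}$. Hence $\Box_t\geq2|t||q-d/2|$ on compactly supported $(p,q)$-forms. Using $-J$ gives the same bound with $p$ in place of $q$. In degrees other than $d$ we therefore have
\[
\Delta+t^2|\vartheta|^2=\tfrac12(\Box_t+\Box_{-t})\geq2|t|.
\]
Optimizing in $t$ gives $\|u\|^2\leq\|(d+d^*)u\|\,\||\vartheta|u\|$.

Apply this to $u=\kappa(f/R)\alpha$, where $\alpha\in\cH^j(M)$ and $\kappa$ is a cutoff equal to $1$ near $0$. As $R\to\infty$, the two factors on the right are $o(R^{-1/2})$ and $O(R^{1/2})$. So $\alpha=0$.
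\end{proof}

\section{$L^2$ Harmonic Forms on an Admissible K\"ahler Manifold}\label{sec3}
Throughout this section $(M,\omega)$ is admissible and $Z=h^{-1}(0)$, a compact set. We shall prove the following.

\begin{theorem}
($=$ Theorem \ref{general}) The map $\cH^d(M)\to H^d(M)$ is injective, with image $H^d_!(M)$.
\end{theorem}

In Subsection \ref{ss31} we construct a family of projective manifolds $Y$ that contain copies of a neighbourhood of $Z$. In Subsection \ref{ss32} we prove a spectral gap on $Y$ and identify the monodromy invariant classes. In Subsection \ref{ss33} we show that every harmonic form on $M$ defines such a class.

\subsection{A family of branched covers}\label{ss31}

\begin{lemma}\label{cpt}
There are a projective manifold $X$ containing a neighbourhood of $Z$, a K\"ahler form $\omega_0$ on $X$, and morphisms $z_1,\dots,z_m:X\to\PP^1$ such that:
\begin{enumerate}
\item $Z=\{z_1=\dots=z_m=0\}$;
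\item for each set of indices $S$, the map $(z_j)_{j\in S}$ is a submersion at every point of $X\setminus Z$ where it vanishes;
\item near $Z$ we have $\omega=\omega_0+dd^c\phi$ for a smooth function $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The variety $\bigl((M\times\C)\setminus(Z\times0)\bigr)/\C^*$ is the K\"ahler reduction of $M\times\C$ at any level above $\max_Zf$. It is a compact K\"ahler orbifold containing $M$. On $M$, its K\"ahler form differs from $\omega$ by $dd^c$ of the Kempf--Ness potential \cite{BGL}.

Resolve its singularities and the indeterminacy of $h$ by blowing up outside $M$. We get a projective manifold $X_0\supset M$, a morphism $X_0\to\PP^m$ extending $h$, and a K\"ahler form on $X_0$ satisfying (3). Since $h$ is proper, the preimage of $0\in\C^m\subset\PP^m$ is still $Z$.

Let $\ell_1,\dots,\ell_m$ be general linear forms on $\PP^m$ vanishing at $0$, and let $\ell_1',\dots,\ell'_m$ be general linear forms. Define $X\subset X_0\times(\PP^1)^m$ by the homogenized equations $\ell_i=z_i\ell_i'$. Near $Z$ the $\ell'_i$ do not vanish, so $X\to X_0$ is an isomorphism there. The $\ell_i$ span the forms vanishing at $0$, which gives (1).

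Outside $Z$, the equations $\ell_j=0$ for $j\in S$ and $\ell_i=z_i\ell_i'$ for $i\notin S$ are general members of linear systems without base points. Bertini's theorem gives the smoothness of $X$ and (2). For $\omega_0$, add the Fubini--Study forms of the factors $\PP^1$ to the form on $X_0$; they have potentials near $Z$.
\end{proof}

Let $\cB\cong\C^{2m}$ be the space of tuples $s=(s_1,\dots,s_m)$ of polynomials of degree at most two with $s_i(0)=1$. Regard the $s_i$ as sections of $\cO_{\PP^1}(2)$, and define
\[
\cY=\{(x,s,y):x\in X,\ s\in\cB,\ y_i\in\cO(1)_{z_i(x)},\ y_i^2=s_i(z_i(x))\}.
\]
This variety is smooth: the $i$-th equation can be solved for a coefficient of $s_i$ where $z_i\neq0$, and for $y_i$ where $z_i=0$. The group $G=\{\pm1\}^m$ acts by changing the signs of the $y_i$. We call a form or a class \emph{anti-invariant} if each of these $m$ involutions multiplies it by $-1$.

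Let $\Sigma_j\subset\PP^1$ consist of $0$ and the roots of $s_j$. By Lemma \ref{cpt}(2) and generic smoothness, there is a dense Zariski open set $\cB^\circ\subset\cB$ on which each $s_j$ has two distinct finite roots and
\begin{equation}\label{trans}
(z_j)_{j\in S(x)}\text{ is a submersion at each }x\in X\setminus Z,\quad\text{where }S(x)=\{j:z_j(x)\in\Sigma_j\}.
\end{equation}
Thus $\cY$ is a smooth projective family over $\cB^\circ$. Fix $s\in\cB^\circ$, let $Y$ be the fibre, and choose a root $p_i$ of each $s_i$.

Over a small neighbourhood $U$ of $Z$, the cover $Y\to X$ consists of $2^m$ copies of $U$. One of them has all $y_i=1$ along $Z$. For a form $u$ with compact support in $U$, let $\tilde u$ be the anti-invariant form on $Y$ equal to $2^{-m/2}u$ on that copy.

Fix an invariant K\"ahler form $\omega_Y$ on $Y$ equal to $\omega_0$ over a neighbourhood of $Z$. For instance, add to $\omega_0$ a small multiple of $\sum_idd^c(\kappa_i|y_i|^2)$, where $\kappa_i$ is an invariant cutoff around $\{y_i=0\}$.

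\begin{lemma}\label{flows}
\begin{enumerate}
\item For each $i$ there are a disc $D_i$ centred at $p_i$ and a $G$-equivariant flow $\varrho_t$ on $z_i^{-1}(D_i)\subset Y$ covering the rotations of $D_i$, such that $\varrho_{2\pi}$ is the $i$-th involution. For $j\neq i$, this flow preserves $z_j$ wherever $z_j$ lies in a fixed neighbourhood of $\Sigma_j$.
\item Every element of $\pi_1(\cB^\circ,s)$ acts on $H^*(Y)$ through a $G$-equivariant diffeomorphism $F$ which is the identity over a neighbourhood of $Z$, and which preserves each $z_j$ near $\{z_j=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (\ref{trans}), near each $x\in X$ with $z_i(x)=p_i$ we can lift the two coordinate vector fields of $D_i$ so that they annihilate $dz_j$ for $j\in S(x)\setminus\{i\}$. Choose these neighbourhoods so that the other $z_j$ stay away from $\Sigma_j$, and patch finitely many of the lifts by a partition of unity. The resulting lifts annihilate $dz_j$ wherever $z_j$ is near $\Sigma_j$, for every $j\neq i$.

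Integrating along rays from $p_i$, and shrinking $D_i$, gives a trivialization $z_i^{-1}(D_i)\cong D_i\times z_i^{-1}(p_i)$ in $X$. On each slice $D_i\times\{x\}$, either $z_j$ is constant or it stays away from $\Sigma_j$. So the part of $Y$ over this set is also a product, whose first factor is the double cover of $D_i$ branched at $p_i$. Rotate that factor.

(2) Along a smooth loop $s(t)$, construct in the same way a time-dependent vector field $V_t$ on $X$ with three properties: $V_t=0$ near $Z$; $dz_j(V_t)=0$ near $\{z_j=0\}$; and $dz_j(V_t)=\dot p(t)$ near $\{z_j=p(t)\}$, for each root $p(t)$ of $s_j(t)$. Its flow carries the local equations of the branch divisors to one another, so it lifts smoothly to the covers and trivializes the family along the loop. Since $s_j(t)(0)=1$ for all $t$, each sheet over $Z$ returns to itself.
\end{proof}

\subsection{The spectral gap and the invariant classes}\label{ss32}
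From now on $\nu$ refers to anti-invariant forms on $Y$.

\begin{proposition}\label{gap}
Let $\eta=\sum_jz_j^*\eta_j$, where the $\eta_j$ are smooth semipositive $(1,1)$-forms on $\PP^1$. Then $[\eta]$ acts as zero on anti-invariant cohomology, and there is a constant $C$ such that
\[
\nu(\omega_Y+R\eta)\leq C(1+R)\qquad\text{for all }R\geq0.
\]
\end{proposition}
\begin{proof}
Replacing each $\eta_j$ by another semipositive form with the same integral changes $R\eta$ by $dd^c$ of a function of size $O(R)$. By Proposition \ref{pot}, we may thus assume that $\eta_j$ is rotation invariant and supported in a very small disc around $p_j$.

Fix $i$ and let $\varrho_t$ be the flow of Lemma \ref{flows}(1), with generator $\zeta$. It preserves the symmetric tensors associated with all the forms $z_j^*\eta_j$. On a compact invariant set containing the support of $z_i^*\eta_i$, the maps $\varrho_t$, $0\leq t\leq2\pi$, are therefore bi-Lipschitz for $\omega_Y+R\eta$, uniformly in $R$. In this metric we also have
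\[
|\zeta|\leq C(1+R)^{1/2},\qquad|z_i^*\eta_i|\leq C(1+R)^{-1}.
\]
Hence the operator
\[
K_iu=-\frac12\,z_i^*\eta_i\wedge\int_0^{2\pi}\varrho_t^*\iota_\zeta u\,dt
\]
has $L^2$ norm at most $C(1+R)^{-1/2}$.

For anti-invariant $u$ we have $\varrho_{2\pi}^*u-u=-2u$. Cartan's formula then gives $L_\eta=dK+Kd$, where $K=\sum_iK_i$. This proves the first claim, and shows that $\|PL_\eta P\|\leq C\nu^{-1/2}(1+R)^{-1/2}$. By Lemma \ref{var},
\[
\Bigl|\frac{d}{dR}\sqrt\nu\Bigr|\leq C(1+R)^{-1/2}.
\]
Integrating from $R=0$ proves the second claim.
\end{proof}

\begin{proposition}\label{inv}
Let $c\in H^d(Y)$ be anti-invariant and fixed by $\pi_1(\cB^\circ,s)$, and let $V$ be a small neighbourhood of $Z$. Then $c=[\tilde\beta]$ for a closed form $\beta$ with compact support in $V$.
\end{proposition}
\begin{proof}
By Deligne's global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}, $c$ is the restriction of a class on a smooth compactification of $\cY$, and hence of a class on $\cY$. By averaging, we may take the latter to be anti-invariant.

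Let $\cY'$ be the part of $\cY$ over $X\setminus Z$. For $x\notin Z$ there is an $i$ with $z_i(x)\neq0$. The fibre of $\cY'$ over $x$ then has the factor
\[
\{(s_i,y_i):y_i^2=s_i(z_i(x))\}\cong\C^2,
\]
and the $i$-th involution acts trivially on its compactly supported cohomology. By the Leray spectral sequence, $H_c^*(\cY')$ has no anti-invariant part. By Poincar\'e duality, neither has $H^*(\cY')$.

So $c$ vanishes on the part of $Y$ over $X\setminus Z$. Subtracting $d$ of a cut-off primitive, we get an anti-invariant representative supported over $V$.
\end{proof}

\subsection{The proof of Theorem \ref{general}}\label{ss33}
Choose diffeomorphisms $F$ as in Lemma \ref{flows}(2) for a finite set of generators of $\pi_1(\cB^\circ,s)$. Put $r=\sum|z_j|^2$ and $U=\{r<\delta^2\}$. Take $\delta$ so small that the following hold:
\begin{itemize}
\item Lemma \ref{cpt}(3) holds near $\overline U$;
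\item over $U$, the cover is trivial, $\omega_Y=\omega_0$, and each $F$ is the identity;
\item each $F$ preserves $z_j$ where $|z_j|<2\delta$.
\end{itemize}
Let $\eta=\sum z_j^*\eta_0$, where $\eta_0\geq0$ is supported in $\{|z|<2\delta\}$ and equals $dd^c|z|^2$ on $\{|z|\leq\delta\}$. Put $U'=\{r<\delta^2/4\}$.

\begin{lemma}\label{glue}
There are invariant K\"ahler forms $\Omega_T$ on $Y$, for $T\geq0$, such that:
\begin{enumerate}
\item $\Omega_T=\varphi_T^*\omega$ over $U'$;
\item $\nu(\Omega_T)\leq Ce^{2T}$;
\item each $F$ is bi-Lipschitz for $\Omega_T$, uniformly in $T$;
\item the $L^2$ norm of the harmonic representative of an anti-invariant class does not depend on $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequality $|df|^2\leq2f$ gives $f\circ\varphi_t\leq e^{2t}f$ for $t\geq0$. So on $U$,
\[
\varphi_T^*\omega=\omega_0+dd^c\phi_T,\qquad\phi_T=\phi+\int_0^Tf\circ\varphi_t\,dt,\qquad|\phi_T|\leq Ce^{2T}.
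\]
Take $R=C_1e^{2T}$, with $C_1$ so large that $|\phi_T|\leq R\delta^2/8$.

Let $\Psi$ be a regularized maximum of $\phi_T$ and $R(r-\delta^2/2)$. It equals the first function on $U'$, and the second where $r\geq3\delta^2/4$. Both functions are strictly $\omega_0$-plurisubharmonic, and hence so is $\Psi$. The function $\psi=\Psi-R(r-\delta^2/2)$ has compact support in $U$ and size $O(R)$. Pull it back to $Y$ and define
\[
\Omega_T=\omega_Y+R\eta+dd^c\psi.
\]
Over $U$ this is $\omega_0+dd^c\Psi$, so it is K\"ahler and satisfies (1). Propositions \ref{pot} and \ref{gap} give (2).

For (3), note that $F$ is the identity over $U$. Elsewhere $\Omega_T=\omega_Y+R\eta$, and $F$ preserves the symmetric tensor of $\eta$.

By the Hodge--Riemann relations, the norm in (4) is determined by the Hodge decomposition, the intersection form and the action of $[\Omega_T]$ on anti-invariant cohomology. By Proposition \ref{gap}, this action is that of $[\omega_Y]$.
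\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose $\epsilon$ so that $V=\{|h_j|<\epsilon\text{ for all }j\}$ lies in $U'$. By Definition \ref{adm}(2), there is $b>0$ such that $\varphi_{-T}$ maps $\{f\leq be^{2T}\}$ into $V$ for all large $T$. Let $\chi_T=\kappa(e^{-2T}f)$, where $\kappa$ is $1$ near $0$ and vanishes beyond $b$. Then $|d\chi_T|\leq Ce^{-T}$, and the support of $d\chi_T$ leaves every compact set as $T\to\infty$.

Let $\alpha\in\cH^d(M)$, and let $u_T$ be the anti-invariant extension of $\varphi_T^*(\chi_T\alpha)$. Norms on $Y$ are taken with respect to $\Omega_T$. By Lemma \ref{glue}(1),
\[
\|u_T\|\to\|\alpha\|,\qquad\|(d+d^*)u_T\|=o(e^{-T}).
\]
Let $\gamma_T$ be the harmonic projection of $u_T$. By Lemma \ref{glue}(2),
\begin{equation}\label{close}
\|u_T-\gamma_T\|\to0.
\end{equation}
By Lemma \ref{glue}(4), the classes $[\gamma_T]$ are bounded in a fixed finite-dimensional space. Along a subsequence they converge to a class $c$.

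We have $F^*u_T=u_T$. So (\ref{close}) and Lemma \ref{glue}(3) give $\|F^*\gamma_T-\gamma_T\|\to0$. The harmonic representative has the least norm in its class, and hence $F^*c=c$. Thus $c$ is monodromy invariant.

Apply the same construction to $*\bar\alpha$, obtaining $u'_T$, $\gamma'_T$ and $c'$ along a common subsequence. By (\ref{close}),
\begin{equation}\label{pair}
\|\alpha\|^2=\lim\int_Yu_T\wedge u'_T=\lim\int_Y\gamma_T\wedge\gamma_T'=\int_Yc\cup c'.
\end{equation}
By Proposition \ref{inv}, $c'=[\tilde\beta]$ with $\beta$ closed and compactly supported in $V$.

The flow $\varphi_{-t}$, $t\geq0$, maps $V$ into itself. So $\beta_T=\varphi_T^*\beta$ is cohomologous to $\beta$ in $H_c^d(V)$. By Lemma \ref{glue}(1), $\|\tilde\beta_T\|=\|\beta\|_{L^2(M)}$. Using (\ref{close}) once more,
\[
\int_Yc\cup c'=\lim\int_Y\gamma_T\wedge\tilde\beta_T=\lim\int_Yu_T\wedge\tilde\beta_T=\lim\int_M\chi_T\alpha\wedge\beta=\int_M\alpha\wedge\beta.
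\]
If $\alpha$ is exact, the last integral vanishes, and (\ref{pair}) gives $\alpha=0$. This proves injectivity.

Finally, project closed compactly supported $d$-forms orthogonally to $\cH^d(M)$. By the Kodaira decomposition, this changes a form by an $L^2$ limit of exact forms, so it preserves the de Rham class. If $\alpha\in\cH^d(M)$ is orthogonal to all these projections, then $*\bar\alpha$ pairs trivially with $H^d_c(M)$. It is then exact, and hence zero. Since $\cH^d(M)$ is finite-dimensional by injectivity, the projections fill it, and its image is $H^d_!(M)$.
\end{proof}

\section{Moduli Spaces of Parabolic Higgs Bundles}\label{sec4}

\subsection{Admissibility}

\begin{lemma}\label{higgs}
The $L^2$ metric on $\cM$ satisfies the hypotheses of Proposition \ref{van}.
\end{lemma}
\begin{proof}
The group $\C^*$ acts by scaling the Higgs field $\Phi$, and acts on the holomorphic symplectic form with weight one. Normalize the metric as the quotient of $\|\dot A\|^2+\|\dot\Phi\|^2$. The Hamiltonian of the circle action is then $f=\frac12\|\Phi\|^2_{L^2}$. The generator of this action is the horizontal projection of $(0,\sqrt{-1}\Phi)$, so $|df|^2\leq\|\Phi\|^2=2f$.

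Let $h$ be the Hitchin map $(\operatorname{tr}\Phi^j)_{2\leq j\leq n}$, which is proper \cite{Yok}. Here $\operatorname{tr}\Phi^j$ is a $j$-differential with poles of order at most $j-1$ at the marked points. On the finite-dimensional space of such differentials, $q\mapsto\int|q|^{2/j}$ is continuous, homogeneous of degree $2/j$, and positive away from $0$. Pointwise we have $|\operatorname{tr}\Phi^j|^{2/j}\leq C|\Phi|^2$. So every linear coordinate of $\operatorname{tr}\Phi^j$ is bounded by $Cf^{j/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quot}]
Let $\C^*$ act by scaling the representation, and let $f$ be half the squared norm on the level set. As above, $|df|^2\leq2f$. Take for $h$ a set of homogeneous generators of the invariant polynomials. It is proper because $M$ is projective over the affine quotient, and $|h_j|\leq Cf^{w_j/2}$ by homogeneity. The holomorphic symplectic form has weight two. Apply Theorem \ref{general} and Proposition \ref{van}.
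\end{proof}

\subsection{The pure part of the cohomology}
Assume from now on that $\mu$ is indivisible. We use the notation and the facts (A1)--(A5) of Appendix \ref{app}. For a smooth variety, write $PH^j=W_jH^j$ for the pure part of its cohomology.

\begin{lemma}\label{aff}
If $N$ is a smooth affine variety of dimension $d$, then $H^d_!(N)=PH^d(N)$.
\end{lemma}
\begin{proof}
Resolving a projective closure at infinity gives a smooth compactification $\overline N$ with an ample divisor supported on the boundary. The image $E$ of $H_c^d(N)\to H^d(\overline N)$ is a sub-Hodge structure killed by this ample class. By the Hodge--Riemann relations, the intersection form is non-degenerate on $E$.

By duality, $E^\perp$ is the kernel of $H^d(\overline N)\to H^d(N)$. So $E$ maps onto the image of this restriction, which is $PH^d(N)$.
\end{proof}

Let $\mathcal R=H^*_{\PGL_n}(\prod_i\cO_i)$. Each $\cO_i$ is an affine bundle over a flag variety, so $\mathcal R$ is pure.

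\begin{lemma}\label{kir}
The natural map $\mathcal R\to H^*(Q)$ is surjective.
\end{lemma}
\begin{proof}
Attach a new vertex of dimension one to the centre of the quiver, with complex parameter zero. For a suitable generic stability condition, the resulting quiver variety is
\[
Q^+=\{(u,\ell,N)\in\mathcal X\times T^*\PP^{n-1}:\mathfrak m_0(u)+N=0\}/\PGL_n,
\]
where $\ell\in\PP^{n-1}$ and the cotangent vector $N$ is regarded as a nilpotent matrix. By (A4), every class on $Q^+$ comes from $H^*_{\PGL_n}(\prod\cO_i\times\PP^{n-1})$.

The locus $N=0$ is a $\PP^{n-1}$-bundle $\pi:\mathsf P\to Q$. It is a closed submanifold $\iota:\mathsf P\to Q^+$, whose normal bundle is the relative cotangent bundle. For $c\in H^*(Q)$, therefore,
\[
\pi_*\iota^*\iota_*\pi^*c=(-1)^{n-1}n\,c.
\]
Write $\iota_*\pi^*c$ as the image of an equivariant class. The left side is then the image of the integral of that class along $\PP^{n-1}$, which lies in $\mathcal R$.
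\end{proof}

The next proposition is the numerical form of the purity conjecture of \cite{Hau2,HLV}, for general eigenvalues.

\begin{proposition}\label{pure}
For $\tau$ in a dense Zariski open subset of $\TT$, we have $\dim PH^j(\cM_B(\tau))=b_j(Q)$ for all $j$.
\end{proposition}
\begin{proof}
The torus $\TT$ is connected because $\mu$ is indivisible. The mixed Hodge numbers of $\cM_B(\tau)$ are constant on a dense Zariski open set $\TT^\circ$ of generic tuples, so it suffices to treat one point of $\TT^\circ$. Choose generic additive eigenvalues $\xi$ with $e^\xi\in\TT^\circ$. By analyticity, $\tau=e^{\epsilon^2\xi}$ lies in $\TT^\circ$ for all small $\epsilon>0$.

We first prove the inequality $\geq$. On any compact subset of $\mathcal X$, the equivariant maps
\[
\mathfrak m_\epsilon=\epsilon^{-2}\log\Bigl(\prod_je^{\epsilon A_j}e^{\epsilon B_j}e^{-\epsilon A_j}e^{-\epsilon B_j}\prod_ie^{\epsilon^2X_i}\Bigr)\in\mathfrak{sl}_n
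\]
converge smoothly to $\mathfrak m_0$ as $\epsilon\to0$. The map $\mathfrak m_0$ is a submersion along its zero set, since $\PGL_n$ acts freely there.

As $H^*(Q)$ is finite-dimensional, there is a compact $\operatorname{PU}_n$-invariant set $\mathcal K\subset\mathfrak m_0^{-1}(0)$ such that $H^*(Q)\to H^*_{\operatorname{PU}_n}(\mathcal K)$ is injective. For small $\epsilon$, the implicit function theorem gives an equivariant map $\mathcal K\to\mathfrak m_\epsilon^{-1}(0)$ close to the inclusion. In particular it is equivariantly homotopic to the inclusion, as a map to $\mathcal X$.

Exponentiation sends $\mathfrak m_\epsilon^{-1}(0)$ to the representation variety of $\cM_B(\tau)$, and identifies each $\cO_i$ with the corresponding conjugacy class. So an element of $\mathcal R$ which vanishes on $\cM_B(\tau)$ vanishes on $\mathcal K$, and hence on $Q$. The image of $\mathcal R$ in $H^*(\cM_B(\tau))$ is pure. Lemma \ref{kir} now gives
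\begin{equation}\label{ineq}
\dim PH^j(\cM_B(\tau))\geq b_j(Q)\qquad\text{for all }j.
\end{equation}

We next compare the sums over $j$, using the Lefschetz symmetry of the holomorphic symplectic form. By (A3) with $j=d_\mu-2l$,
\[
PH^{d_\mu-2l}\cong\operatorname{Gr}^W_{d_\mu+2l}H^{d_\mu}\qquad(l\geq0).
\]
The left sides exhaust the pure part, because $\cM_B(\tau)$ is affine and has only even weights. The right sides exhaust $\operatorname{Gr}^WH^{d_\mu}$, because it is smooth. With (A2) and (A1) we obtain
\[
\sum_j\dim PH^j=b_{d_\mu}(\cM_B(\tau))=\HH_\mu(-1,0)=\HH_\mu(0,-1)=\sum_jb_j(Q).
\]
So equality holds in (\ref{ineq}) for every $j$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\begin{lemma}\label{coef}
For $g\geq1$, the coefficient of $q^g$ in $\HH_\mu(0,\sqrt q)$ is $1$ if $g=1$, and $0$ if $g\geq2$.
\end{lemma}
\begin{proof}
Put $z=0$ and $w^2=q$ in (\ref{gen}). A cell with arm $a>0$ and leg $l$ contributes $q^{(g-1)(2l+1)}$. A cell with $a=0$ contributes $-q^{g+(2g-1)l}/(1-q^{l+1})$.

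Each row has one cell with $a=0$. So every non-empty partition contributes a multiple of $q^g$, and one with at least two rows contributes a multiple of $q^{2g}$. Since $2g\geq g+1$, we have $\operatorname{Log}\Xi\equiv\Xi-1$ modulo $q^{g+1}$, and in degree $n$ only the one-row partition $(n)$ remains. Now $\tilde H_{(n)}(\mathbf x;0,q)=h_n(\mathbf x)$ and $\langle h_n,h_{\mu^i}\rangle=1$. Therefore
\[
\HH_\mu(0,\sqrt q)\equiv q^{g+(g-1)(n-1)}\pmod{q^{g+1}}.
\]
The lemma follows because $n\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first sentence follows from Lemma \ref{higgs}, Proposition \ref{van} and Theorem \ref{general}. The isomorphism commutes with $\Gamma$, so it remains to compute $H^d_!(\cM)^\Gamma$ for indivisible $\mu$.

By constructibility, $\dim H^d_!(\cM'_B(\tau))^\Gamma$ is constant on a dense Zariski open subset of $\TT$. Shrink this set so that Proposition \ref{pure} holds on it. A small change of generic weights, keeping the parabolic degree zero, does not change the manifold $\cM$. The corresponding eigenvalues fill an open subset of the maximal compact subgroup of $\TT$, which is Zariski dense. By (A5), we may therefore replace $\cM$ by $\cM_B'(\tau)$ with $\tau$ in the chosen set.

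We have $\cM_B=(\cM_B'\times(\C^*)^{2g})/\Gamma$, and the pure cohomology of $(\C^*)^{2g}$ lies in degree zero. Hence $PH^*(\cM_B')^\Gamma=PH^*(\cM_B)$. Since $d=d_\mu-2g$, Lemma \ref{aff} and Proposition \ref{pure} give
\[
\dim H^d_!(\cM)^\Gamma=\dim PH^{d_\mu-2g}(\cM_B(\tau))=b_{d_\mu-2g}(Q).
\]
By (A1), this is $m_v$ for $g=0$, and in general it is the coefficient of $q^g$ in $\HH_\mu(0,\sqrt q)$. Lemma \ref{coef} finishes the proof.
\end{proof}

\appendix
\section{Recollections on Character Varieties}\label{app}
We follow \cite{HLV}. Let $\TT$ be the group of tuples $\tau=(\tau^i_j)$ of non-zero complex numbers with $\prod(\tau^i_j)^{\mu^i_j}=1$. A tuple is \emph{generic} if the following two conditions hold. For each $i$, the $\tau^i_j$ are distinct. For $0<n'<n$, no choice of $n'$ eigenvalues at each marked point, counted with multiplicity, has total product $1$.

For such $\tau$, let $\mathcal C_i\subset\operatorname{GL}_n$ be the semisimple conjugacy class with eigenvalues $\tau^i_j$ of multiplicities $\mu^i_j$. The character variety is
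\[
\cM_B(\tau)=\Bigl\{A_j,B_j\in\operatorname{GL}_n,\ X_i\in\mathcal C_i:\prod_{j=1}^gA_jB_jA_j^{-1}B_j^{-1}\prod_{i=1}^kX_i=1\Bigr\}\Big/\PGL_n.
\]
Let $\cM_B'(\tau)$ be the subvariety where $\det A_j=\det B_j=1$. The group $\Gamma$ acts on it by multiplying the $A_j$ and $B_j$ by $n$-th roots of unity.

Generic additive eigenvalues $\xi$ are defined in the same way, with sums in place of products. They exist when $\mu$ is indivisible. They give adjoint orbits $\cO_i$ and
\[
\mathcal X=\mathfrak{gl}_n^{2g}\times\prod_i\cO_i,\qquad\mathfrak m_0=\sum_j[A_j,B_j]+\sum_iX_i,\qquad Q=\mathfrak m_0^{-1}(0)/\PGL_n.
\]
The actions of $\PGL_n$ defining $\cM_B$ and $Q$ are free. When non-empty, both quotients are smooth affine varieties of dimension
\[
d_\mu=n^2(2g-2+k)-\sum_{i,j}(\mu^i_j)^2+2.
\]
The variety $Q$ is a quiver variety for the star-shaped quiver with $g$ loops added at the centre.

With $\tilde H_\pi$ the modified Macdonald polynomials, and $a,l$ the arm and leg lengths of a cell of the partition $\pi$, put
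\begin{equation}\label{gen}
\Xi=\sum_\pi\prod_{\text{cells of }\pi}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\prod_{i=1}^k\tilde H_\pi(\mathbf x_i;z^2,w^2).
\end{equation}
Using the plethystic logarithm, the Hall pairing and the complete symmetric functions, define
\[
\HH_\mu(z,w)=(z^2-1)(1-w^2)\Bigl\langle\operatorname{Log}\Xi,\prod_ih_{\mu^i}(\mathbf x_i)\Bigr\rangle.
\]
It is symmetric in $z$ and $w$ \cite{HLV}, and it is a polynomial \cite{Mel1}. We use the following theorems.

\begin{itemize}
\item[(A1)] For indivisible $\mu$, the odd Betti numbers of $Q$ vanish, and $\sum_{j\geq0}b_{d_\mu-2j}(Q)q^j=\HH_\mu(0,\sqrt q)$ \cite{HLV}. For $g=0$, one has $b_{d_\mu}(Q)=m_v$ \cite{CBV}.
\item[(A2)] $\sum_j\dim H_c^j(\cM_B)\,t^j=t^{d_\mu}\HH_\mu(-1,t)$ \cite{Mel2}.
\item[(A3)] The cohomology of $\cM_B$ has only even weights, and the $l$-th power of the class of the holomorphic symplectic form induces an isomorphism $\operatorname{Gr}^W_{d_\mu-2l}H^j\cong\operatorname{Gr}^W_{d_\mu+2l}H^{j+2l}$ for all $j$ and all $l\geq0$ \cite{Mel3}.
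\item[(A4)] For a quiver variety with generic stability and a vertex of dimension one, the cohomology is generated by the Chern classes of the tautological bundles \cite{MN}. This holds for any complex parameter, since varying that parameter gives a topologically trivial family on which the tautological bundles are defined; see the appendix to \cite{CBV}.
\item[(A5)] For $\tau^i_j=e^{2\pi\sqrt{-1}a^i_j}$, the non-abelian Hodge correspondence is a $\Gamma$-equivariant homeomorphism $\cM\cong\cM'_B(\tau)$ \cite{Sim,Kon,BB}.
\end{itemize}

\end{document}
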